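\documentclass[1p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}
\begin{frontmatter}

\title{Oscillatory Motions in the Isosceles Three Body Problem: Existence without a Small Parameter, and Kolmogorov's Conjecture for Chaotic Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the spatial isosceles three body problem, the model in which oscillatory motions were discovered. We prove that all sixteen combinations of past and future final motions occur for all masses and on all unbounded levels of negative energy and nonzero angular momentum, outside a proper analytic set of parameters. Three equal masses are covered, and in the Sitnikov problem no eccentricity is exceptional. On the same levels the oscillatory motions are nowhere dense, and those with a positive Lyapunov exponent have Lebesgue measure zero. The proofs use neither perturbation theory nor a computer.
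\end{abstract}

\end{frontmatter}

\section{Introduction}

In the spatial isosceles three body problem, two bodies of mass $m$ stay opposite to each other with respect to a fixed axis, and a third body of mass $M$ moves along that axis. These motions form an invariant subsystem of the unrestricted three body problem. We set the gravitational constant to one and take $2m+M=1$. Let $(\rho,\theta)$ be the polar coordinates of one body of the pair around the axis, and let $z$ be the height of the third body above the pair. Then $c=\rho^2\dot\theta$ is constant, and
\begin{equation}\label{eq:main}
\ddot\rho=\frac{c^2}{\rho^3}-\frac{a}{\rho^2}-\frac{M\rho}{d^3},\qquad
\ddot z=-\frac{z}{d^3},\qquad d=\sqrt{\rho^2+z^2},\quad a=\frac m4=\frac{1-M}{8}.
\end{equation}
The total energy is $2mh$, where
\[
h=\frac{\dot\rho^2}{2}+\frac{c^2}{2\rho^2}-\frac a\rho+M\Big(\frac{\dot z^2}{2}-\frac1d\Big).
\]
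The case $M=1/3$ is that of three equal masses. The case $M=0$ is the Sitnikov problem.

Up to scaling, a level with $c\ne0$ is determined by the number
\[
e^2=1+2hc^2/a^2 .
\]
Oscillatory motions require $h<0$, and for $e^2<0$ the level is bounded. We therefore take $0<e<1$. The number $e$ is the eccentricity of the pair when the third body is at rest at infinity. On such a level $\rho$ is bounded, and the final motions of Chazy \cite{Chazy} are the following, as $t\to\pm\infty$:
\begin{itemize}
\item $H^\pm$ (hyperbolic): $|z|\to\infty$ and $|\dot z|$ has a positive limit.
\item $P^\pm$ (parabolic): $|z|\to\infty$ and $\dot z\to0$.
\item $B^\pm$ (bounded): $\limsup|z|<\infty$.
\item $OS^\pm$ (oscillatory): $\limsup|z|=\infty$ and $\liminf|z|<\infty$.
\end{itemize}

Two questions about oscillatory motions go back to their discovery. The first is whether they are a feature of the problem at large, or only of its perturbative regimes. The second is whether they have Lebesgue measure zero, as conjectured by Kolmogorov and Alekseev \cite{Ale81}. This paper addresses both. Below, \emph{discrete} means without accumulation points in the interval considered.

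\begin{theorem}\label{th:main}
There is a closed analytic subset $\cX\subset(0,1)^2$, of measure zero, such that for every $(M,e)\in[0,1)\times(0,1)$ outside $\cX$ the corresponding level of \eqref{eq:main} satisfies
\[
X^+\cap Y^-\neq\emptyset\qquad\text{for all }X,Y\in\{H,P,B,OS\},
\]
and contains a compact invariant set of positive topological entropy. Moreover:
\begin{enumerate}
\item $\cX$ has no point with $M\le e/13$. In particular, the conclusion holds in the Sitnikov problem for every eccentricity.
\item For every $M\le1/3$, the values of $e$ with $(M,e)\in\cX$ form a discrete subset of $(0,1)$ which does not accumulate at $1$.
\item For every $M$ outside a discrete subset of $(1/3,1)$, these values of $e$ form a discrete subset of $(0,1)$.
\end{enumerate}
\end{theorem}

Let $F$ be the map from one passage through $z=0$ to the next. The Lyapunov exponent of an orbit is $\lambda=\limsup_{k\to\infty}\frac1k\log\|DF^k\|$.

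\begin{theorem}\label{th:size}
Let $(M,e)\in[0,1)\times(0,1)$ be outside $\cX$. On the corresponding level:
\begin{enumerate}
\item The set $OS^+\cup OS^-$ is nowhere dense.
\item The oscillatory orbits with $\lambda>0$ form a set of Lebesgue measure zero.
\end{enumerate}
\end{theorem}

By Fubini's theorem, Item 2 holds in the whole phase space of \eqref{eq:main} for every $M$ as in Items 2 and 3 of Theorem~\ref{th:main}. The natural way for Kolmogorov's conjecture to fail would be a chaotic sea of positive area extending to infinity. Positive metric entropy has recently been announced for the standard map \cite{OpenAI,Slij}, to which the return map near infinity is closely related. Theorem~\ref{th:size} rules out this scenario.

We do not prove the full conjecture: oscillatory orbits with $\lambda=0$ are not excluded from having positive measure. Nor do we prove that $\cX$ is empty, although we expect it to be.

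The first oscillatory orbits were constructed by Sitnikov \cite{Sit} for $M=0$. Alekseev \cite{Ale68} obtained all combinations of final motions for small $M$. Moser \cite{Moser} treated $M=0$ and small $e$, and observed that analyticity extends the result to all but a discrete set of eccentricities. Moeckel studied small angular momentum, using passages near triple collision, in the isosceles problem \cite{Moe84} and in the planar problem \cite{Moe07}. Guardia, Mart\'in, Paradela and Seara \cite{GMPS} treated the planar problem at large angular momentum. For the restricted planar circular problem with a large Jacobi constant, see \cite{LS,Xia,GMS}.

Little is known away from these limits. Capi\'nski, Guardia, Mart\'in, Seara and Zgliczy\'nski \cite{CGMSZ}, whose work is the starting point of this paper, gave a computer assisted proof for the restricted planar circular problem with the Sun--Jupiter mass ratio, on one energy level. Pasiut \cite{Pas} did so for the Earth--Moon system. Paradela and Terracini \cite{PT} used variational methods for almost every angular momentum in a restricted problem with colliding primaries. The closest work on \eqref{eq:main} is by Hu, Liu, Ou, Qiao and Salom\~ao \cite{HLOQS}. They find infinitely many periodic and parabolic orbits on the unbounded levels, and state further results as an alternative, according to whether or not the parabolic manifolds coincide. Here we show that coincidence can occur only for parameters in $\cX$.

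Concerning the size of the set of oscillatory motions, the results we know are those of Gorodetski and Kaloshin \cite{GK} and of Garrido, Mart\'in and Paradela \cite{GMP}. They give full Hausdorff dimension in restricted problems, for a residual subset of an open set of parameters. We know of no earlier result on the measure in any of these models.

\subsection{Moser's scheme and how it is carried out here}

Moser's scheme has three steps. One constructs the manifolds of parabolic orbits, shows that they cross, and builds symbolic dynamics near a crossing. The first step is McGehee's theorem, which we apply in Section~\ref{sec:infinity}. For the third we use a topological window, in the spirit of \cite{Sit,Ale68,CGMSZ}, so that transversality is not needed.

The second step is the one that usually calls for a small parameter or a computer. In Section~\ref{sec:splitting} we use the angle $\theta$ as time. The pair then becomes a linear oscillator, driven by a positive force exerted by the third body. An inequality for the Fourier transform of this force shows, for all parameters, that some parabolic orbit is captured at its first passage.

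When the third body is heavy, the manifolds may meet only after several passages. In Section~\ref{sec:proof} we show that they either cross or coincide entirely, and that coincidence is a closed analytic condition on $(M,e)$. The use of analyticity in a parameter goes back to \cite{Moser,Xia}.

Theorem~\ref{th:size} is proved in Section~\ref{sec:size}. It rests on the principle, due to Bowen and Ruelle \cite{BR} in the uniform case and to Pesin \cite{Pesin} in general (see also \cite{BV}), that a hyperbolic set of positive measure contains whole unstable curves, up to null sets. We show that one such curve would be stretched across the escaping region.

\section{Preliminaries}

We scale so that $c=1$, write a prime for $d/d\theta$, and put
\[
u=\frac1\rho,\qquad \zeta=\dot z,\qquad \xi=uz,\qquad g=(1+\xi^2)^{-3/2},\qquad
\varepsilon=\frac{\zeta^2}{2}-\frac1d,\qquad \kappa=ae .
\]
Equations \eqref{eq:main} become
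\begin{equation}\label{eq:theta}
u''+u=a+Mg,\qquad z'=\zeta/u^2,\qquad \zeta'=-\xi g ,
\end{equation}
and the level is given by
\begin{equation}\label{eq:level}
(u-a)^2+u'^2+2M\varepsilon=\kappa^2 .
\end{equation}
From $\xi'u-\xi u'=\zeta$ and $1-M=8a$ we obtain
\begin{equation}\label{eq:xi}
\xi''+\xi=\frac{a\xi}{u}\,(1-8g),\qquad \varepsilon'=-g\,u' .
\end{equation}
Since $\varepsilon\ge-u$ and $\kappa<a$, equation \eqref{eq:level} confines $u$ to a compact subinterval of $(0,2(a+M))$. So the flow is complete, and increments of $t$ and of $\theta$ are comparable. Constants denoted by $K$, $K_0$ or $b$ are positive and depend only on $(M,e)$.

We identify $(z,\zeta)$ with $(-z,-\zeta)$ and consider the section $\Sigma=\{z=0,\ \zeta>0\}$ of the level. For $M>0$ it is a round open disc in the $(u,u')$ plane. For $M=0$ it is a half cylinder. In both cases $\partial\Sigma$ corresponds to the solution $z\equiv0$.

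While $z>0$, it is a strictly concave function of $t$. Hence every orbit with $z\not\equiv0$ meets $\Sigma$. An orbit starting in $\Sigma$ either returns to $z=0$, or has $z\to\infty$ with $\zeta$ decreasing to a limit $\zeta_\infty\ge0$. Accordingly,
\[
\Sigma=\cR\cup\gamma^s\cup\cH ,
\]
where $\cR$ is the set of points that return, $\gamma^s=\{\zeta_\infty=0\}$ and $\cH=\{\zeta_\infty>0\}$.

While $z$ and $\zeta$ are positive, the function $\zeta^2/2-1/z$ does not decrease. So $\cH$ consists of the points whose orbit ascends into the region $\zeta^2>2/z$. In particular $\cH$ and $\cR$ are open, jointly in the point and the parameters. By the same monotonicity and time reversal,
\begin{equation}\label{eq:zeta}
\zeta^2\le 2/z\qquad\text{along parabolic ascents and along returning excursions.}
\end{equation}

Time reversal acts on $\Sigma$ by the involution $\sigma:u'\mapsto-u'$. We set
\[
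\cE^+=\gamma^s\cup\cH,\qquad \cE^-=\sigma\cE^+,\qquad \gamma^u=\sigma\gamma^s .
\]
The return map $F:\cR\to\Sigma\setminus\cE^-$ is an analytic diffeomorphism, and $F^{-1}=\sigma F\sigma$. It preserves the area $|d\rho\wedge d\dot\rho|$ if $M>0$, and the area $|\zeta\,d\zeta\wedge dt|$ if $M=0$. The involution $\sigma$ preserves these areas too, and $\cR$ has finite area.

We say that $x$ \emph{escapes at step $n$} if $F^n(x)$ is defined and lies in $\cE^+$. The sets $F^k(\cE^-)$, $k\ge0$, are pairwise disjoint, each taken where $F^k$ is defined. This gives the classical fact:
\begin{equation}\label{eq:capture}
\text{almost every point with infinite future has infinite past, and conversely.}
\end{equation}

For $x\in\cR$, let $\Theta(x)$ be the increment of $\theta$ until the return, and let $z_{\max}$ be the height of the excursion. By Sturm comparison, the time spent in $0<z\le1$ is bounded. For $z\ge1$ we have $\ddot z\le-1/(Kz^2)$, so $\zeta^2\ge\frac2K(1/z-1/z_{\max})$. Integrating,
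\begin{equation}\label{eq:height}
\min\{\theta,\Theta-\theta\}\le K\big(1+z(\theta)^{3/2}\big)\qquad\text{for }0\le\theta\le\Theta .
\end{equation}
Points close to $\partial\Sigma$ belong to $\cR$ and have bounded $\Theta$. The function $\Theta$ is continuous, and it tends to infinity exactly when $x$ approaches $\gamma^s$, or equivalently when $z_{\max}\to\infty$.

\section{Description of the isosceles problem at infinity}\label{sec:infinity}

We use the following form of McGehee's theorem; see \cite{McG,Moser}, and \cite{BFM} for the dependence on parameters.

\begin{theorem}[McGehee]\label{th:McGehee}
Consider the system
\[
\frac{d\mathrm x}{d\ell}=-k\,\mathrm x^3(\mathrm y+g_1),\qquad
\frac{d\mathrm y}{d\ell}=-k\,\mathrm x^3(\mathrm x+g_2),\qquad k>0,
\]
where the $g_i(\mathrm x,\mathrm y,\ell)=O(\mathrm x^2+\mathrm y^2)$ are real analytic and $2\pi$-periodic in $\ell$. The points with $\mathrm x>0$ whose forward solutions stay near the origin and tend to it form a graph $\mathrm y=\chi(\mathrm x,\ell)=\mathrm x+O(\mathrm x^2)$. The function $\chi$ is $C^\infty$ up to $\mathrm x=0$. For $\mathrm x>0$ it is analytic, jointly with any parameters on which the system depends analytically.
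\end{theorem}

Put $w=u-a-iu'$, so that $w'=iw-iMg$. Let $\mathrm x=\sqrt{2/z}$ and $\mathrm y=\zeta$. Near $\mathrm x=\mathrm y=0$, equation \eqref{eq:level} gives $|w|=\kappa+O(\mathrm x^2+\mathrm y^2)$ as an analytic function of $\mathrm x$, $\mathrm y$ and $\phi=\arg w$. There
\begin{equation}\label{eq:phi}
\phi'=1+O(z^{-3}) .
\end{equation}
Take as independent variable the angle $\ell(\phi)$, with $d\ell$ proportional to $d\phi/(a+\kappa\cos\phi)^2$. Then \eqref{eq:theta} has the form required in Theorem~\ref{th:McGehee}.

Let $q=\mathrm y-\chi(\mathrm x,\ell)$. The invariance of the graph gives
\[
dq/d\ell=k\,\mathrm x^3\big(1+O(|\mathrm x|+|\mathrm y|)\big)\,q .
\]
Thus near the origin $q$ keeps its sign and $|q|$ does not decrease. It follows that ascending orbits with $q>0$ are hyperbolic and that those with $q<0$ return.

Fix a large $Z$. By \eqref{eq:zeta}, the part $z\ge Z$ of any parabolic ascent or returning excursion lies in the region just described. For $x\in\Sigma$ near $\gamma^s$, let $\phi^+(x)$ and $q^+(x)$ be the values of $\phi$ and $q$ at the first arrival at $z=Z$. Every point of $\{z=Z,\ \zeta>0\}$ flows backwards to $\Sigma$, so we obtain the following.

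\begin{proposition}\label{prop:collar}
The functions $(\phi^+,q^+)$ are analytic coordinates on an annular neighbourhood $\cU$ of $\gamma^s$, and locally they depend analytically on $(M,e)$. In $\cU$, the sets $\cH$, $\gamma^s$ and $\cR$ are given by $q^+>0$, $q^+=0$ and $q^+<0$.
\end{proposition}

So $\gamma^s$ is an analytic Jordan curve, with $\cR$ on one side and $\cH$ on the other, and $\cR$ is the side adjacent to $\partial\Sigma$. For $M>0$, the sets $\cE^\pm$ are closed discs of equal area. On $\sigma\cU$ we use the coordinates $\phi^-=-\phi^+\circ\sigma$ and $q^-=q^+\circ\sigma$. Thus $\phi^-$ is the value of $\phi$ at the preceding descent through $z=Z$.

\begin{lemma}\label{lem:winding}
If $x\in\cR$ and $\Theta(x)$ is large, then $x\in\cU$, $F(x)\in\sigma\cU$, and
\[
|q^+(x)|+|q^-(F(x))|\le K\,\Theta(x)^{-1/3},\qquad
\phi^-(F(x))=\phi^+(x)+\Psi(x)\pmod{2\pi},
\]
where $\Psi$ is a continuous real function with $|\Psi-\Theta|\le K_0$.
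\end{lemma}

\begin{proof}
At the top of the excursion $|q|=\chi\le Kz_{\max}^{-1/2}$, and $|q|$ does not decrease on the way up. By \eqref{eq:height}, this bounds $q^+(x)$. The bound for $q^-(F(x))$ follows by time reversal. Let $\Psi$ be the increment of $\phi$ while $z\ge Z$. The time spent below $Z$ is bounded, and by \eqref{eq:height} so is the integral of $z^{-3}$ over $z\ge Z$. Now use \eqref{eq:phi}.
\end{proof}

\section{Splitting of the parabolic manifolds}\label{sec:splitting}

Let $x\in\cE^+$. Follow its orbit from $\theta=0$, and denote the initial values by $u_0,u_0',\zeta_0,\varepsilon_0$. Note that $\varepsilon_0=\zeta_0^2/2-u_0$. Define
\[
C=\int_0^\infty g\cos\theta\,d\theta,\qquad S=\int_0^\infty g\sin\theta\,d\theta .
\]
These integrals converge, because $\xi\to\infty$ and
\begin{equation}\label{eq:impulse}
\int_\theta^\infty\xi g=\zeta(\theta)-\zeta_\infty\le\zeta(\theta).
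\end{equation}
The next lemma is the key estimate of the paper.

\begin{lemma}\label{lem:key}
For every $x\in\cE^+$,
\[
C>-\frac{2\varepsilon_0}{\sqrt3\,\zeta_0},\qquad S>-\frac{\zeta_0}{\sqrt3}.
\]
If $x\in\gamma^s$, then also $C<1+\sqrt{a+M}$.
\end{lemma}

\begin{proof}
Where $0<\xi\le\sqrt3$ we have $8g\ge1$, so $\xi''+\xi\le0$ by \eqref{eq:xi}. If $\xi\le\sqrt3$ and $\xi'\le0$ held at some $\theta>0$, then $\xi$ would decrease to zero. This is impossible for an escaping orbit. Hence there is $\theta_*$ such that $\xi'>0$ on $[0,\theta_*]$, $\xi(\theta_*)=\sqrt3$, and $\xi>\sqrt3$ for all $\theta>\theta_*$.

On $[0,\min\{\theta_*,\pi\}]$ the function $\xi'\sin\theta-\xi\cos\theta$ starts at $0$ and does not increase. As $\xi'>0$, this forces $\theta_*<\pi/2$. It also shows that $\xi/\sin\theta$ does not increase, so it is at most $\xi'(0)=\zeta_0/u_0$. Therefore
\[
\xi'\le\xi\cot\theta\le\frac{\zeta_0}{u_0}\cos\theta\qquad\text{on }(0,\theta_*] .
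\]
For $\theta>\theta_*$ we have $\cos\theta+\xi/\sqrt3>0$. Using \eqref{eq:impulse},
\[
C+\frac{\zeta_0}{\sqrt3}
>\int_0^{\theta_*}g\Big(\cos\theta+\frac{\xi}{\sqrt3}\Big)d\theta
\ge\frac{u_0}{\zeta_0}\int_0^{\sqrt3}\frac{1+\xi/\sqrt3}{(1+\xi^2)^{3/2}}\,d\xi
=\frac{2u_0}{\sqrt3\,\zeta_0}.
\]
This is the first inequality. The second follows from \eqref{eq:impulse}, since $\sin\theta+\xi/\sqrt3>0$ for all $\theta>0$.

For the third, \eqref{eq:impulse} gives $C\le\sin\theta_*+\zeta(\theta_*)/\sqrt3$. By \eqref{eq:zeta}, $\zeta(\theta_*)^2\le2u(\theta_*)/\sqrt3<3(a+M)$.
\end{proof}

Solving the first equation of \eqref{eq:theta}, we find $u=a+A\cos\theta+B\sin\theta+o(1)$ as $\theta\to\infty$, where
\begin{equation}\label{eq:AB}
A=u_0-a-MS,\qquad B=u_0'+MC,\qquad A^2+B^2=\kappa^2-M\zeta_\infty^2 .
\end{equation}
The last relation is the limit of \eqref{eq:level}. More precisely,
\[
u'(\theta)=-A\sin\theta+B\cos\theta-M\int_\theta^\infty g(s)\cos(\theta-s)\,ds .
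\]
Integrating $\varepsilon'=-gu'$ then gives the exact identity
\begin{equation}\label{eq:exchange}
\varepsilon_0-\frac{\zeta_\infty^2}{2}=-AS+BC-\frac M2\,(C^2+S^2).
\end{equation}

\begin{lemma}\label{lem:degree}
As $x$ runs over $\gamma^s$, the pair $(A,B)$ takes every value on the circle $A^2+B^2=\kappa^2$.
\end{lemma}

\begin{proof}
We have $A-iB=\lim we^{-i\theta}$. Let $\theta_Z$ be the value of $\theta$ at which the orbit reaches $z=Z$. Then
\[
\arg(A-iB)=\phi^+(x)-\theta_Z+\int_{\theta_Z}^\infty(\phi'-1)\,d\theta .
\]
By \eqref{eq:phi} and \eqref{eq:impulse}, the integral converges uniformly on $\gamma^s$. So the last two terms are continuous real functions on $\gamma^s$, and the map has degree $\pm1$.
\end{proof}

\begin{proposition}\label{prop:splitting}
For every $(M,e)\in[0,1)\times(0,1)$, the curve $\gamma^u$ has a point in $\cR$. In particular, $\gamma^u\ne\gamma^s$.
\end{proposition}

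\begin{proof}
Take $x\in\gamma^s$ with $A=0$ and $B=-\kappa$. By \eqref{eq:exchange}, $\varepsilon_0\le-\kappa C$.

Suppose that $\varepsilon_0>0$. Lemma~\ref{lem:key} gives $\varepsilon_0<2\kappa\varepsilon_0/(\sqrt3\,\zeta_0)$, so $\zeta_0<2a/\sqrt3$. By \eqref{eq:AB} and the bound on $S$,
\[
u_0=a+MS>a-\frac{2a}{3}=\frac a3 .
\]
But $\varepsilon_0>0$ also gives $u_0<\zeta_0^2/2<2a^2/3\le a/12$. This contradiction shows that $\varepsilon_0\le0$, and hence that $C>0$.

The point $\sigma x\in\gamma^u$ has the same $u_0,\zeta_0,\varepsilon_0$ as $x$, and the opposite $u_0'$. Suppose that it lies in $\cE^+$, and mark its quantities with a tilde. Lemma~\ref{lem:key} gives $\tilde C>0$, and \eqref{eq:AB} gives
\[
\tilde B=\kappa+M(C+\tilde C).
\]
If $M>0$, this contradicts $\tilde A^2+\tilde B^2\le\kappa^2$. If $M=0$, then $\tilde A=0$ and $\tilde B=\kappa$, so \eqref{eq:exchange} gives $\varepsilon_0\ge\kappa\tilde C>0$, again a contradiction. Hence $\sigma x\in\cR$.
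\end{proof}

We also need some levels on which the discs $\cE^+$ and $\cE^-$ meet.

\begin{proposition}\label{prop:meet}
We have $\cE^+\cap\cE^-\ne\emptyset$ in each of the following cases:
\begin{enumerate}
\item $0<M\le e/13$.
\item $0<M\le1/3$, and $e$ is close enough to $1$, depending on $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
It is enough to find a point of $\cE^+$ with $u_0'=0$, since it is fixed by $\sigma$.

In the first case, the point used in Proposition~\ref{prop:splitting} has $u_0'=-\kappa-MC<0$. A point of $\gamma^s$ with $B=\kappa$ has $u_0'=\kappa-MC$. Here $a+M\le5/26$, so $C<1.44$ by Lemma~\ref{lem:key}. Also $\kappa\ge1.5\,e/13$. So this second point has $u_0'>0$, and $u_0'$ vanishes somewhere on $\gamma^s$.

In the second case, we return to \eqref{eq:main} with a small $c>0$. Start at $z=0$, $\rho=1$, $\dot\rho=0$, with $h=0$. Then $\zeta_0^2/2=1+(a-c^2/2)/M$. The function $I=\rho^2+Mz^2$ satisfies $\dot I(0)=0$ and $\ddot I=2a/\rho+2M/d>0$. Hence $I\ge1$, and $d^2\ge\max\{z^2,\,1+(1-M)z^2\}$. As long as $\zeta>0$,
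\[
\frac{\zeta_0^2-\zeta^2}{2}=\int\frac{z\,dz}{d^3}\le\frac1{1+\sqrt M}+\sqrt M=1+\frac{M}{1+\sqrt M}.
\]
For $M\le1/3$ we have $(1-M)(1+\sqrt M)\ge1>8M^2$, that is, $a/M>M/(1+\sqrt M)$. So for a fixed small $c$, the speed $\zeta$ has a positive lower bound, and the orbit enters the region $\zeta^2>2/z$. It still does so when $\zeta_0$ is lowered slightly. This gives every small $h<0$, and hence every $e$ close to $1$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Overview of the proof}

\begin{definition}
A level is \emph{doubled of order $n\ge0$} if $F^n$ is defined on $\gamma^u$ and $F^n(\gamma^u)=\gamma^s$. It is \emph{split} if, for some $j\ge0$, the function $q^+\circ F^j$ is defined on an arc of $\gamma^u$ and changes sign there at an isolated zero.
\end{definition}

We let $\cX$ be the set of those $(M,e)\in(0,1)^2$ whose level is doubled. We first show that all other levels are split, and that $\cX$ is small. We then construct the final motions on a split level.

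For $M=0$ the first step is immediate. The sets $\cR$ and $\sigma\cR$ are annuli adjacent to $\partial\Sigma$, of equal finite area, bounded by $\gamma^s$ and $\gamma^u$. They differ by Proposition~\ref{prop:splitting}, so neither contains the other. Hence $\gamma^u$ meets both $\cR$ and $\cH$, and by analyticity the level is split with $j=0$.

\subsection{Doubled and split levels}

In this subsection $M>0$.

\begin{lemma}\label{lem:discs}
If $F^n$ is defined on $\gamma^u$, then it is defined on $\cE^-$. If moreover $F^n(\gamma^u)\subset\cE^+$, then $F^n(\cE^-)=\cE^+$ and the level is doubled of order $n$.
\end{lemma}

\begin{proof}
Suppose that $F^i$ is defined on $\cE^-$ for some $i<n$. The disc $F^i(\cE^-)$ has the same area as $\cE^+$, and its boundary lies in $\cR$. It cannot contain $\cE^+$ in its interior, so it is disjoint from $\cE^+$. The first claim follows by induction. For the second, the closed disc $F^n(\cE^-)$ is contained in $\cE^+$ and has the same area.
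\end{proof}

\begin{lemma}\label{lem:ends}
Let $I\subset\gamma^u$ be an open arc whose points all escape at step $n$. Then $F^n$ is defined at the endpoints of $I$.
\end{lemma}

\begin{proof}
Otherwise an endpoint $x$ escapes at a step $i<n$. Since $\cH$ is open, $F^i(x)\in\gamma^s$. Along $F^i(I)$, as we approach $F^i(x)$, the angle $\phi^+$ converges and $\Theta\to\infty$. By Lemma~\ref{lem:winding}, $F^{i+1}(I)$ accumulates on every point of $\gamma^u$, and in particular on a point $y\in I$. All points of $F^{i+1}(I)$ escape at step $n-i-1<n$. But $F^n$ is defined on a neighbourhood of $y$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:dichotomy}
Every level is doubled or split.
\end{proposition}

\begin{proof}
We first find an open arc of $\gamma^u$ whose points all escape at the same step. By \eqref{eq:capture}, some point of $\inter\cE^-$ escapes. Let $j$ be the first step at which this happens. Then $G=F^j(\inter\cE^-)$ is an open set which meets $\cH$ and has the same area as $\cH$.

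Suppose that $\cH\subset G$. Then $G=\cH$. Since $\cR$ is open, every point of $\gamma^u$ escapes at some step $i\le j$. For each $i$, the points that escape at step $i$ form a locally closed set. Finitely many of these sets cover $\gamma^u$, so one of them contains an arc.

Suppose instead that $\cH\not\subset G$. Being connected, $\cH$ contains a point $y\notin G$ of the form $y=\lim F^j(x_k)$, with $x_k\in\inter\cE^-$. The backward orbit of $y$ reaches $\cE^-$ after some number $i\le j$ of steps, since otherwise $F^{-j}(y)=\lim x_k$ would lie outside $\cE^-$. If $i<j$, then $F^{-i}(y)$ is a limit of the points $F^{j-i}(x_k)\notin\cE^-$. If $i=j$, then $F^{-i}(y)\notin\inter\cE^-$ because $y\notin G$. In both cases $F^{-i}(y)\in\gamma^u$. As $\cH$ is open, an arc around this point escapes at step $i$.

Now let $I$ be a maximal open arc whose points escape at a common step $n$. If $I=\gamma^u$, the level is doubled by Lemma~\ref{lem:discs}. Otherwise let $x$ be an endpoint of $I$. By Lemma~\ref{lem:ends}, $F^n$ is defined near $x$, and by maximality $F^n(x)\in\gamma^s$. The analytic function $q^+\circ F^n$ on $\gamma^u$ is nonnegative on one side of $x$, but on no full neighbourhood of $x$. So it changes sign at an isolated zero.
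\end{proof}

\begin{proposition}\label{prop:X}
The set $\cX$ is closed and analytic, has measure zero, and satisfies Items 1--3 of Theorem~\ref{th:main}.
\end{proposition}

\begin{proof}
Let $\cX_n$ be the set of parameters whose level is doubled of order $n$. By Proposition~\ref{prop:splitting}, $\cX_0$ is empty. For a parameter in $\cX_n$, Lemma~\ref{lem:discs} shows that $\cE^-,F(\cE^-),\dots,F^n(\cE^-)=\cE^+$ are disjoint discs of equal area. Hence $n$ is locally bounded, and the levels of Proposition~\ref{prop:meet} are not in $\cX$. This gives Item 1.

We claim that $\cX_n$ is closed. Let $p_k\in\cX_n$ converge to $p\in(0,1)^2$. Recall that $\cR$ and $\cH$ are open jointly in the parameters. So at $p$, every point of $\gamma^u$ escapes at a step at most $n$, and none of them lands in $\cH$. Thus the level $p$ is not split, and it is doubled of some order $i\le n$. By Lemma~\ref{lem:discs}, $F^i(\inter\cE^-)=\cH$ at $p$. Then for large $k$, some point of $\cE^-$ escapes at step $i$ on the level $p_k$. This forces $i=n$.

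Near a point of $\cX_n$, the map $F^n$ is defined on $\gamma^u$, and $\cX_n$ is given by the vanishing of $q^+\circ F^n$ on $\gamma^u$. By Proposition~\ref{prop:collar}, this is an analytic condition on $(M,e)$. Consequently, each of the segments $\{M=\mathrm{const}\}$ and $\{e=\mathrm{const}\}$ is either contained in $\cX_n$ or meets it in a discrete set.

By Item 1, no segment $\{e=\mathrm{const}\}$ is contained in $\cX_n$. So these segments meet $\cX$ in discrete sets, and $\cX$ has measure zero. If a segment $\{M=M_0\}$ is contained in $\cX_n$, then $M_0$ belongs to the discrete set $\{M:(M,1/2)\in\cX\}$. Moreover $M_0>1/3$, by Proposition~\ref{prop:meet}. Together with the second case of that proposition, this gives Items 2 and 3.
\end{proof}

\subsection{Construction of the final motions}

Fix a split level. Choose a short closed interval $J$ of values of $\phi^-$ around the sign change, and a small $\eta>0$. We obtain a window
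\[
N=\{\phi^-\in J,\ |q^-|\le\eta\}
\]
with the following properties. The map $F^j$ is defined on $N$, and $F^j(N)$ lies in a disc in $\cU$ on which $\phi^+$ varies by less than $1$. One of the two sides $\{\phi^-\in\partial J\}$ of $N$ is sent into $\cH$, and the other into $\cR$.

A \emph{crossing} of $N$ is a path in $N$ joining these two sides. A crossing of $\sigma N$ is the image of such a path under $\sigma$. Let $L=2K_0+8\pi$.

\begin{lemma}\label{lem:crossing}
There is $n_0$ such that the following holds for all $n\ge n_0$. Let $\alpha$ be a path in $\cR$ along which $\Theta$ goes from $n$ to $n+L$ without leaving $[n,n+L]$. If $\phi^+$ changes by less than $4\pi$ along $\alpha$, then $F(\alpha)$ contains a crossing of $N$. Otherwise $\alpha$ contains a crossing of $\sigma N$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:winding}, for large $n$ we have $|q^+|\le\eta$ on $\alpha$ and $|q^-|\le\eta$ on $F(\alpha)$. Also, $\Psi$ increases by at least $8\pi$ along $\alpha$. So if $\phi^+$ changes by less than $4\pi$, then $\phi^-\circ F$ changes by more than $4\pi$. An angle that changes by at least $4\pi$ runs across any given interval of length less than $2\pi$.
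\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Propositions~\ref{prop:dichotomy} and \ref{prop:X}, it remains to construct the orbits on a split level. Increase $n_0$ so that $\Theta\circ F^j<n_0$ on the side of $N$ which is sent into $\cR$. Put $T=F^{j+1}$ and, for integers $n\ge n_0$,
\[
N_n=\{x\in N:\ F^j(x)\in\cR,\ \ n\le\Theta(F^j(x))\le n+L\}.
\]
These sets are compact, and $T$ is continuous on each of them.

Let $\alpha$ be a crossing of $N$. The path $F^j(\alpha)$ starts in $\cR$ with $\Theta<n_0$, meets $\gamma^s$, and ends in $\cH$. Before it first meets $\gamma^s$, the function $\Theta$ tends to infinity along it. By Lemma~\ref{lem:crossing}, for every $n\ge n_0$ there is a subpath of $\alpha$ in $N_n$ whose image under $T$ is a crossing of $N$. By induction, for every finite word $n_1,\dots,n_k$ there is a subpath of $\alpha$ which visits $N_{n_1},\dots,N_{n_k}$ in this order and whose image under $T^k$ is a crossing.

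We now prescribe the past and the future.
\begin{description}
\item[($P^-$), ($H^-$)] Start from the crossing $\{q^-=0\}$, respectively $\{q^-=\eta\}$.
\item[($P^+$), ($H^+$)] End at a point of the last crossing which lies in $N\cap F^{-j}(\gamma^s)$, respectively on the side of $N$ which is sent into $\cH$.
\item[($B^\pm$)] Use a constant sequence of symbols, infinite in that time direction.
\item[($OS^\pm$)] Use an unbounded sequence of symbols, infinite in that time direction.
\end{description}
Every finite part of such a prescription is realized by an orbit. All the conditions involved are compact, so the whole prescription is realized too.

An orbit with infinitely many symbols returns infinitely often to $z=0$. The heights of its excursions are bounded if and only if the symbols are. This gives the sixteen combinations.

Finally, fix $n\ge n_0$ and $n'>n+L$. The points whose $T$-orbits stay in the disjoint sets $N_n$ and $N_{n'}$ form a compact set, on which $T$ has the full shift on two symbols as a factor. The return times are bounded on this set, so the flow has positive topological entropy.
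\end{proof}

\section{The size of the set of oscillatory motions}\label{sec:size}

Throughout this section the level is split. We call a point of $\Sigma$ \emph{hyperbolic} if its orbit belongs to $H^+\cup H^-$. Such points form an open set.

\begin{lemma}\label{lem:long}
For every $\delta>0$ there is $\delta'>0$ with the following property. If a path in $\Sigma$ joins a point of $\cR$ at distance at least $\delta$ from $\gamma^s$ to a point at distance at most $\delta'$ from $\gamma^s$, then it contains a hyperbolic point.
\end{lemma}

\begin{proof}
We may assume that the path avoids $\cH$. At its first point, $\Theta$ is bounded by some $n\ge n_0$ which depends only on $\delta$. If $\delta'$ is small, then $\Theta$ exceeds $n+L$ somewhere along the path before the path meets $\gamma^s$. So Lemma~\ref{lem:crossing} applies to a subpath. A crossing of $N$ contains a point of $H^+$, and a crossing of $\sigma N$ contains a point of $H^-$.
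\end{proof}

\begin{proof}[Proof of Theorem \ref{th:size}]
It suffices to work in $\Sigma$. By time reversal and \eqref{eq:capture}, it suffices to consider $OS^+$. A point $x$ belongs to $OS^+$ if and only if it has infinite future and
\begin{equation}\label{eq:deep}
\liminf_{k\to\infty}\dist(F^k(x),\gamma^s)=0 .
\end{equation}
We use one consequence of area preservation. Let $V$ be a set of positive area whose points have infinite future. Then there is $\delta>0$ such that
\begin{equation}\label{eq:shallow}
\text{for every }k\ge0,\ F^k(V)\text{ has a point at distance at least }2\delta\text{ from }\gamma^s .
\end{equation}
Indeed, it is enough that the $2\delta$-neighbourhood of $\gamma^s$ have smaller area than $V$.

\emph{Item 1.} Suppose that $OS^+$ is dense in an open disc $V$. Then $V$ avoids the open set $H^+$. It also avoids $P^+$, since the points of $P^+$ are limits of points of $H^+$. So all points of $V$ have infinite future. By \eqref{eq:capture}, $V$ avoids the open set $H^-$ as well.

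Each $F^k(V)$ is therefore path connected and contains no hyperbolic point. Take $\delta$ from \eqref{eq:shallow} and $\delta'$ from Lemma~\ref{lem:long}. By \eqref{eq:deep}, some $F^k(V)$ comes within $\delta'$ of $\gamma^s$. This contradicts Lemma~\ref{lem:long}.

\emph{Item 2.} Suppose that $OS^+\cap\{\lambda>0\}$ has positive area. By the Appendix, it contains a compact set $\Lambda$ of positive area with properties (a)--(c) of Theorem~\ref{th:KS}.

The points with infinite past and finite future form a null set, by \eqref{eq:capture}. By (b) and (c), for almost every $x\in\Lambda$, almost every point of the curve $W^u(x)$ has infinite future. Fix such an $x$ which is also a density point of $\Lambda$, and put $W=W^u(x)$. Since $H^+$ is open, $W$ avoids it. Since all points of $W$ have infinite past, $W$ contains no hyperbolic point.

We claim that $F^k(W)\subset\cR$ for all $k$. Otherwise, at the first $k$ for which this fails, the arc $F^k(W)$ would join $F^k(x)\in\cR$ to a point of $\gamma^s$. This is excluded by Lemma~\ref{lem:long}.

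Let $V$ be the part of $\Lambda$ in a small neighbourhood of $x$. It has positive area. By (a), for each $y\in V$ the curve $W^s(y)$ meets $W$ at a point $\hat y$. By (b), $\dist(F^k(y),F^k(\hat y))\to0$, uniformly in $y\in V$.

Take $\delta$ from \eqref{eq:shallow}. For all large $k$, the arc $F^k(W)$ then has a point at distance at least $\delta$ from $\gamma^s$. By \eqref{eq:deep}, for infinitely many $k$ it also has a point within $\delta'$ of $\gamma^s$, namely $F^k(x)$. By Lemma~\ref{lem:long}, $W$ contains a hyperbolic point. This contradiction completes the proof.
\end{proof}

\section{Appendix}

We state the part of Pesin theory for maps with singularities that was used above, and check its hypothesis. See \cite[Parts I and II]{KS}.

\begin{theorem}[Pesin, Katok--Strelcyn]\label{th:KS}
Let $F$ be a diffeomorphism between open subsets of a compact surface, preserving a smooth area, whose boundaries lie in a finite union $\mathcal S$ of smooth curves. Assume that the first and second derivatives of $F$ and $F^{-1}$ are bounded by a negative power of the distance to $\mathcal S$. Then every set of positive area, made of points with complete orbits and $\lambda>0$, contains a compact set $\Lambda$ of positive area such that:
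\begin{enumerate}
\item[(a)] Through each $x\in\Lambda$ pass transversal $C^1$ curves $W^s(x)$ and $W^u(x)$, of uniform size, which depend continuously on $x$.
\item[(b)] All forward iterates of $F$ are defined on $W^s(x)$, and all backward iterates on $W^u(x)$. They contract these curves exponentially, uniformly in $x$.
\item[(c)] A set of zero area meets $W^u(x)$ in a set of zero length, for almost every $x\in\Lambda$.
\end{enumerate}
\end{theorem}

We take $\mathcal S=\partial\Sigma\cup\gamma^s\cup\gamma^u$. By time reversal it is enough to estimate $F$.

Where $\Theta$ is bounded, $z$ solves the linear equation $\ddot z=-z/d^3$ with a bounded coefficient, over a bounded time. So the speeds $\zeta$ at departure and at return are comparable. By the implicit function theorem, the first two derivatives of $F$ are bounded by a power of $1/\zeta_0$. Moreover, $\dist(x,\partial\Sigma)\le K\zeta_0$.

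Now let $\Theta$ be large. The speeds at both ends are then bounded below. For a solution of the variational equations of \eqref{eq:theta}, put
\[
\nu=|\delta w|+\frac{|\delta z|}{z}+\sqrt z\,|\delta\zeta|\qquad\text{where }z\ge1 .
\]
There $|\zeta|\le\sqrt{2/z}$ by \eqref{eq:zeta}, and
\[
|\delta g|\le Kz^{-3}\Big(|\delta u|+\frac{|\delta z|}{z}\Big),\qquad
|\delta(\xi g)|\le Kz^{-2}\Big(|\delta u|+\frac{|\delta z|}{z}\Big).
\]
The term $i\,\delta w$ in the equation for $\delta w$ does not change $|\delta w|$. Hence $|\nu'|\le Kz^{-3/2}\nu$. By \eqref{eq:height}, the integral of $z^{-3/2}$ over $z\ge1$ is at most $K\log\Theta$, and the rest of the excursion takes a bounded time. So the derivative of the flow between any two times of the excursion is at most $K\Theta^b$.

The vector field has bounded second derivatives along the excursion. By variation of constants, the second derivative of the flow is also bounded by a power of $\Theta$. Finally, Lemma~\ref{lem:winding} gives $\Theta(x)\le K\dist(x,\gamma^s)^{-3}$. This verifies the hypothesis of Theorem~\ref{th:KS}.

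\end{document}
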